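# Non-existence of Classical Solutions to the Three-dimensional Steady Prandtl System

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, on a flat plate, generic smooth inflow data with crossflow at the wall admit no local classical solution of the three-dimensional steady Prandtl system. Such data may be arbitrarily close to the Blasius flow, with both velocity components and the flow angle monotone. The obstruction is an explicit instability at the wall.

## 1. Introduction and Main Results

We study the steady Prandtl system on a flat plate,

$$
\begin{cases}
uu_x+vu_y+wu_z=u_{yy},\\
uw_x+vw_y+ww_z=w_{yy},\\
u_x+v_y+w_z=0,\\
(u,w)|_{x=0}=(u_0,w_0),\quad (u,v,w)|_{y=0}=0,\quad \lim\limits_{y\to\infty}(u,w)=(U,W).
\end{cases}\tag{1.1}
$$

Here $x\ge0$, $y\ge0$ and $z\in\mathbb T=\mathbb R/\mathbb Z$ are the streamwise, normal and spanwise variables, and $u,v,w$ are the corresponding velocities. The outer flow $(U,W)$ is constant, with $U>0$, so there is no pressure gradient.

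The system describes the thin layer in which a slightly viscous fluid adjusts to the no-slip condition. As long as $u>0$ off the wall, $x$ plays the role of time, and one expects the inflow data $(u_0,w_0)$ to determine the layer downstream.

In two dimensions this expectation is correct. Oleinik constructed solutions locally in $x$, and globally under a favorable pressure gradient [12]. Higher regularity is established in [7], convergence to the Blasius flow in [14], and separation under an adverse pressure gradient in [2].

Much less is known in three dimensions, where the direction $w/u$ of the tangential velocity may turn with $y$. Solvability of the three-dimensional problem is one of the open problems listed by Oleinik and Samokhin [12]. In the steady case, Shen, Wang and Yang [15] proved a stability theorem for a class of profiles that includes the Blasius flow.

The negative results known to us concern the unsteady equations. Gérard-Varet and Dormy [5] found a high-frequency instability at an interior critical point of a shear flow, and Liu, Wang and Yang [9] showed that secondary flow triggers it in three dimensions. This instability leads to ill-posedness of the linearized problem [3, 5, 6] and to failure of Lipschitz dependence for the nonlinear one [6, 8]. The unsteady three-dimensional system is well posed in Gevrey class 2 [10].

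Our purpose is to answer the steady existence question negatively for smooth data, at the level of the nonlinear equations. The notion of solution that we exclude is local in all variables.

**Definition 1.** For $z_*\in\mathbb T$ and $B\ge 3$, put
$$\Omega_B(z_*)=\{0\le x,y\le 1/B,\ |z-z_*|\le 1/B\}.$$
A *classical solution near $z_*$* is a triple with $u,w\in C^4(\Omega_B(z_*))$ and $v\in C^1(\Omega_B(z_*))$, for some $B$, that satisfies the three equations in (1.1) and the conditions at $x=0$ and $y=0$.

Let $\mathcal X$ be the Fréchet space of smooth functions $h(y,z)$ that are supported in $\{y\le1\}$ and vanish to infinite order at $y=0$. For smooth data vanishing at $y=0$, define the open set
$$
Z=\{z\in\mathbb T:\ \partial_yu_0(0,z)>0,\ \ \partial_y^3(w_0/u_0)(0,z)\ne0\}.
$$
Adding $h\in\mathcal X$ to $w_0$ changes neither $Z$ nor any compatibility condition at the corner $x=y=0$.

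**Theorem 1.** *Let $u_0,w_0$ be smooth and vanish at $y=0$. For every $h$ outside a meagre subset of $\mathcal X$, the system (1.1) with data $(u_0,w_0+h)$ has no classical solution near any point of $Z$.*

Let $(u_B,v_B)$ be the Blasius flow, $u_B=F'(y/\sqrt{x+1})$. Then $(u_B,v_B,u_B)$ solves (1.1) with $U=W=1$.

**Corollary 1.** *Let $u_0=u_B(0,\cdot)$, $M\in\mathbb N$ and $\varepsilon>0$. There is a smooth $w_0$ with the following properties.*

1. *$e^y|\partial^\alpha(w_0-u_0)|\le\varepsilon$ for $|\alpha|\le M$.*
2. *The functions $u_0$, $w_0$ and $w_0/u_0$ are strictly increasing in $y$.*
3. *The data satisfy the compatibility conditions of all orders.*
4. *The system (1.1) has no classical solution near any $z\in\mathbb T$.*

**Remark 1.** For compatible data, the first two $y$-derivatives of $w_0/u_0$ vanish at the wall. The third is proportional to the curvature of the skin-friction line, that is, of the integral curve of $(u_y,w_y)|_{y=0}$. Thus $Z$ is the set where the flow is attached and these lines are curved.

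**Remark 2.** The theorem concerns constant pressure and solutions that are $C^4$ up to the corner. We make no claim about weaker solutions or about other pressure distributions.

We add some comments on the proof. An unstable mode alone does not give non-existence. The perturbation $h$ must be small in every $C^M$, whereas the hypothetical solution is only $C^4$, so its roughness could cancel the growth of the mode. Also, monotonicity of $w/u$ excludes the interior critical layers used in [5, 9].

We use oscillations in $z$, a direction in which the viscosity does not act, and concentrate them at the wall. There the linearized system reduces to two coupled complex harmonic oscillators in the fractional dimensions $4/3$ and $8/3$. This model has exactly one unstable eigenvalue and no neutral one. The absence of neutral modes makes every classical solution as regular in $z$ as its data, and the unstable mode then imposes a constraint that generic data violate.

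The strategy of deducing non-existence from forced regularity is that of Métivier [11] for non-hyperbolic first-order systems, and the paralinearization goes back to Bony [1]. Centrifugal instabilities caused by curved stream surfaces appear in the asymptotic literature, for example in [13]. We have not found the present mode there.

Section 2 states the main lemma. Section 3 analyzes the wall mode, Section 4 contains the estimates, and Section 5 proves the results. A product estimate is recorded in the appendix.

### Notations

Set $\omega=e^{i\pi/4}$, $d_1=4/3$, $d_2=8/3$, and, for functions of $r>0$,
$$
\operatorname{div}_jF=r^{1-d_j}\partial_r(r^{d_j-1}F),\qquad \operatorname{Div}(F^1,F^2)=(\operatorname{div}_1F^1,\operatorname{div}_2F^2).
$$
Equations containing these operators are understood weakly, without boundary terms. That is, the $j$-th equation is integrated against $\varphi\,r^{d_j-1}dr$, where $\varphi$ is Lipschitz and compactly supported in $[0,\infty)$, and $\operatorname{div}_jF$ contributes $-\int F\varphi' r^{d_j-1}dr$.

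For functions of $(x,r,z)\in[0,\infty)^2\times\mathbb R$, we write $\|\cdot\|$ for the norm of $L^2(r^{1/3}dx\,dr\,dz)$. The norm of the trace at $x=0$ in $L^2(r^{1/3}dr\,dz)$ is $\|\cdot\|_{\rm in}$.

The letter $k$ denotes a power of $2$. Let $\Pi_k$ be the usual Littlewood–Paley projection in $z$, with symbol supported in $k/2\le|\zeta|\le2k$ and equal to $1$ at $|\zeta|=k$. Put
$$[g]_\sigma=\|g\|+\sup_{k\ge1}k^\sigma\|\Pi_kg\|.$$

## 2. Brief Outline and the Main Lemma

### 2.1. Outline

Crocco's change of variables turns (1.1) into a local system for $\tau=u_y$ and $m=w/u$. A disturbance with spanwise frequency $k$ lives in a layer $y\sim k^{-1/6}$ and varies over distances $x\sim k^{-1/2}$. On these scales it obeys the model of Section 3.

An estimate for the model gains a quarter of a derivative in $z$, and we iterate this gain up to the regularity of the data. We then add to the data a single wave packet that excites the unstable mode. After rescaling, a solution for these data would produce a solution of an ordinary differential system that has none.

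### 2.2. The main lemma

**Lemma 1.** *Let $(u_0,w_0)$ be as in Theorem 1. Let $z_*\in Z$, and let $B\ge3$ and $M\ge1$ be integers. There are $h_k\in\mathcal X$ with $\|h_k\|_{C^M}\to0$ such that the following holds for all large $k$. If $e\in\mathcal X$ and $\|e\|_{C^{M+4}}\le k^{-M-4}$, then the data $(u_0,w_0+h_k+e)$ have no classical solution on $\Omega_B(z_*)$ with $\|(u,w)\|_{C^4}\le B$.*

Until the end of Section 5.1 we fix $u_0,w_0,z_*$ and $B$. A *solution* means a classical solution on $\Omega_B(z_*)$, with $\|(u,w)\|_{C^4}\le B$, whose data are $(u_0,w_0+h)$ for some $h\in\mathcal X$. Constants do not depend on $h$, on the solution, or on $k$.

## 3. The Wall Mode

### 3.1. Preliminaries

Put $\tau_*=\partial_yu_0(0,z_*)>0$. On a fixed neighborhood of the corner point we may use $\eta=u$ in place of $y$. In the variables $(x,\eta,z)$, the functions $\tau=u_y$ and $m=w/u$ are bounded in $C^3$.

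Let $\mathcal L=u\partial_x+v\partial_y+w\partial_z-\partial_y^2$. Since $\mathcal Lu=0$, this operator becomes $\eta\partial_x+w\partial_z-\tau^2\partial_\eta^2$. Differentiating the first equation of (1.1) in $y$ gives $\mathcal Lu_y=u_yw_z-w_yu_z$. The right side equals $\tau w_z$ when the derivative is taken at fixed $\eta$. Together with $\mathcal Lw=0$, this yields
$$
\eta(\tau_x+m\tau_z-\tau m_z)=\tau^2\tau_{\eta\eta},\qquad
\eta^2(m_x+mm_z)=\tau^2(\eta m_{\eta\eta}+2m_\eta).
$$
At the wall, $\tau_\eta=0$ because $u_{yy}=0$, and $m_\eta=0$ by the second equation. With $r=\frac23\eta^{3/2}$ we obtain
$$
\tau_x+m\tau_z-\tau m_z=\tau^2\operatorname{div}_1\tau_r,\qquad
m_x+mm_z=\tau^2\operatorname{div}_2m_r.\tag{3.1}
$$

Set $g_1=\operatorname{div}_1\tau_r$ and $g_2=\operatorname{div}_2m_r$. By (3.1), these are $C^2$ functions of $(x,\eta,z)$ whose $\eta$-derivatives vanish at the wall. Hence they are bounded in $C^1$ as functions of $(x,r,z)$, and they have two bounded $z$-derivatives. Integration from the wall gives
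$$
\tau_r=rp_1,\qquad m_r=rp_2,\qquad p_j=\int_0^1t^{d_j-1}g_j(x,tr,z)\,dt,\tag{3.2}
$$
and the $p_j$ obey the same bounds. At the corner point, $p_2=\kappa$ and $g_2=\frac83\kappa$, where
$$\kappa=\tfrac34\tau_*^{-3}\,\partial_y^3(w_0/u_0)(0,z_*)\neq0 .$$

The system (3.1) is invariant under translation in $z$, under $(z,m)\mapsto(z-m_*x,\,m-m_*)$ for constant $m_*$, and under $(z,m)\mapsto(-z,-m)$. We may therefore assume that $z_*=0$, $m(0,0,0)=0$ and $\kappa>0$.

Put $b=2\tau g_2$ and $b_*=\frac{16}3\tau_*\kappa$. On the box $Q_\delta=[0,\delta]^2\times[-\delta,\delta]$, with $\delta$ small,
$$
|m|+|\tau-\tau_*|+|p_2-\kappa|+|b-b_*|\le C(x+r+|z|).\tag{3.3}
$$
When these functions occur as coefficients, we extend them to $|z|>\delta$ by their values at $z=\pm\delta$. For pairs $f=(f_1,f_2)$, define
$$
\mathcal P_kf=f_x+mf_z-\operatorname{Div}(\tau^2f_r)-\big(k^{-1/2}\tau\,\partial_zf_2,\ k^{1/2}b\,f_1\big).\tag{3.4}
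$$
This is the principal part of the linearization of (3.1), with the variation of $m$ multiplied by $k^{1/2}$.

### 3.2. The model operator

In (3.4), replace $m,\tau,b,\partial_z$ by $\frac\kappa2r^2,\tau_*,b_*,i\zeta$, with $\zeta>0$, and set
$$
\Gamma=(\zeta\kappa\tau_*^2/2)^{1/2},\qquad X=\Gamma x,\qquad t=\Gamma^{1/2}r/\tau_*.\tag{3.5}
$$
After division by $\Gamma$, the two coupling constants have product $i\zeta\tau_*b_*/\Gamma^2=\frac{32}3i$. Multiplying the first component by a constant makes them equal. If $\zeta$ is comparable to $k$, this constant is comparable to $1$ in modulus. The resulting operator is $\partial_X+\mathcal H$, where
$$
\mathcal HA=-\operatorname{Div}A'+it^2A-c\,(A_2,A_1),\qquad c=\sqrt{32/3}\;\omega .
$$

For the rest of Section 3, $\|\cdot\|$ is the norm of $L^2(t^{1/3}dt)$, and $\Theta=\operatorname{diag}(1,\min(1,t)^{2/3})$. We say that $A$ has *finite energy* if $\|\Theta A\|+\|\Theta A'\|<\infty$.

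For such $A$, the component $A_1$ is bounded near $0$ by the Cauchy–Schwarz inequality. Hardy's inequality in dimension $8/3$ controls $\int_0^1|A_2|^2t^{-1/3}dt$. Therefore
$$
\int_0^\epsilon|A|^2t^{1/3}dt\le C\epsilon^{2/3}\big(\|\Theta A\|^2+\|\Theta A'\|^2\big),\qquad 0<\epsilon\le1.\tag{3.6}
$$
In particular, $\|A\|\le C(\|\Theta A\|+\|\Theta A'\|)$.

Put $\Phi(t)=e^{-\omega t^2/2}$ and $\lambda_0=\frac43\omega$.

**Lemma 2.**

(a) *If $\operatorname{Re}\lambda=0$, the only finite-energy solution of $(\lambda+\mathcal H)A=0$ is $A=0$.*

(b) *The equation $(\lambda_0+\mathcal H)A=(0,\Phi)$ has no finite-energy solution.*

*Proof.* Let $A$ be a finite-energy solution of $(\lambda+\mathcal H)A=\mathbf e\,\Phi$, with $\operatorname{Re}\lambda\ge0$ and $\mathbf e\in\mathbb C^2$. The weak formulation gives
$$
t^{d_j-1}A_j'(t)=\int_0^t\bar t^{\,d_j-1}\big[(\lambda+i\bar t^{\,2})A_j-cA_{3-j}-e_j\Phi\big]\,d\bar t .
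$$
By Cauchy–Schwarz, $A'=O(t^{1/3})$ near $0$. Thus $A$ is continuous at $0$ and solves a Volterra equation, so it is determined by $A(0)$. Also, $A$ is bounded at infinity, and the equation shows that all its derivatives grow at most polynomially.

Write $A=\Phi\,a(s)$ with $s=t^2/2$. Then
$$
-2sa_j''-d_ja_j'+4\omega sa_j'+(\lambda+d_j\omega)a_j-ca_{3-j}=e_j.\tag{3.7}
$$
A power series $a=\sum\mathbf a_ns^n$ solves (3.7) if and only if
$$
(n+1)\operatorname{diag}(2n+d_j)\,\mathbf a_{n+1}=N_n\mathbf a_n-\delta_{n0}\mathbf e,
\qquad
N_n=\begin{pmatrix}\lambda+(4n+\frac43)\omega&-c\\-c&\lambda+(4n+\frac83)\omega\end{pmatrix}.
$$
Every choice of $\mathbf a_0$ gives an entire series. By uniqueness, $a$ is entire.

We claim that $a$ is a polynomial. Differentiate (3.7) four times and put $E=\Phi\,a^{(4)}$. This function is smooth, even and polynomially bounded in $t$, and
$$
(\lambda+8\omega+it^2-\Delta_j)E_j=cE_{3-j},\qquad \Delta_j=\partial_t^2+\frac{d_j+7}{t}\partial_t .
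$$
Choose $\beta=(1+\epsilon t^2)^N$, with $N$ so large that $|E|/\beta\to0$ at infinity, and $\epsilon$ so small that $\Delta_j\beta\le\beta$ for $j=1,2$. Suppose that $E\neq0$, and let $|E_j|/\beta$ attain its maximum over $j$ and $t$. At that point $\Delta_j|E_j|\le|E_j|$ and $|E_{3-j}|\le|E_j|$. Multiplying the equation by $\bar E_j$ and taking real parts gives $4\sqrt2-1\le|c|=\sqrt{32/3}$, which is false. This proves the claim.

Now $\det N_n=0$ exactly when
$$
\lambda=\big(-4n-2\pm\tfrac{10}3\big)\omega .
$$
In the half-plane $\operatorname{Re}\lambda\ge0$, this happens only for $n=0$ and $\lambda=\lambda_0$. If $a$ had degree $n\ge1$, we would have $N_n\mathbf a_n=0$, which is impossible. Hence $a$ is constant and $N_0\mathbf a_0=\mathbf e$.

For imaginary $\lambda$ the matrix $N_0$ is invertible, which proves (a). For $\lambda=\lambda_0$ its range is spanned by $(\frac83\omega,-c)$ and does not contain $(0,1)$. This proves (b). ∎

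The kernel of $N_0$ at $\lambda_0$ gives the unstable mode. In the original variables it grows like $\exp\big(x\sqrt{\zeta\mathcal K/6}\big)$, where $\mathcal K=\frac83\kappa\tau_*^2$ is the second derivative $d^2z/dx^2$ of the skin-friction line.

### 3.3. An estimate for the model

**Lemma 3.** *Let $A\in C^1_c([0,\infty)^2)$ solve $(\partial_X+\mathcal H)A=F_0+\operatorname{Div}F_1$. Then*
$$
\int_0^\infty\big(\|A\|^2+\|\Theta A_t\|^2\big)dX\le C\|\Theta A(0)\|^2+C\int_0^\infty\big(\|\Theta F_0\|^2+\|\Theta F_1\|^2\big)dX .
$$

*Proof.* Put $\mathcal F=\|\Theta F_0\|+\|\Theta F_1\|$.

*Step 1: the resolvent.* Suppose that $A\in C_c^1[0,\infty)$ solves $(i\xi+\mathcal H)A=F_0+\operatorname{Div}F_1$, with $\xi\in\mathbb R$. Let $\phi$ be real, with $|\phi|,|\phi'|\le1$. Test the first equation with $\phi\bar A_1$ and the second with $\phi\min(1,t^{-4/3})\bar A_2$. The function $\min(1,t^{-4/3})$ has bounded logarithmic derivative, so (3.6) gives
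$$
\Big|\int\phi\,\big(|\Theta A'|^2+i(\xi+t^2)|\Theta A|^2\big)t^{1/3}dt\Big|
\le C\big(\|\Theta A\|+\|\Theta A'\|\big)\big(\|\Theta A\|+\mathcal F\big).\tag{3.8}
$$
Taking $\phi=1$ and the real part yields $\|\Theta A'\|\le C(\|\Theta A\|+\mathcal F)$.

We claim that $\|\Theta A\|\le C\mathcal F$, uniformly in $\xi$. Otherwise there is a sequence with $\|\Theta A\|=1$ and $\mathcal F\to0$, along which $\|\Theta A'\|$ is bounded. Following a standard device for complex potentials (compare [4]), take
$$\phi=1\ \text{ if }\xi\ge0,\qquad \phi=\max(-1,\min(1,t-t_0))\ \text{ if }\xi=-t_0^2<0 .$$
The imaginary part of (3.8) gives
$$
\int|\phi|\,|\xi+t^2|\,|\Theta A|^2t^{1/3}dt\le C.\tag{3.9}
$$
After passing to a subsequence, there are three cases.

- If $\xi\to+\infty$, then (3.9) contradicts $\|\Theta A\|=1$.
- If $\xi\to-\infty$, fix $0<\epsilon<1$. By (3.9), the set $|t-t_0|\ge\epsilon$ contributes at most $C/(\epsilon^2t_0)$ to $\|\Theta A\|^2$. By the one-dimensional Sobolev inequality, its complement contributes at most $C\epsilon$. This is again a contradiction.
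- If $\xi$ converges, then (3.6), (3.9) and Rellich's theorem give a subsequence that converges strongly in $L^2(t^{1/3}dt)$. Its limit is nonzero and contradicts Lemma 2(a).

This proves the claim. Consequently $\|A\|+\|\Theta A'\|\le C\mathcal F$.

*Step 2: the evolution.* The same test functions, with $\phi=1$, give
$$\frac d{dX}\|\Theta A\|^2+\|\Theta A_t\|^2\le C\big(\|\Theta A\|^2+\mathcal F^2\big).$$
Gronwall's inequality and (3.6) prove the required bound for the integral over $0\le X\le1$.

Next multiply $A$ by a smooth function of $X$ that vanishes near $X=0$ and equals $1$ for $X\ge1$. The additional source term has just been estimated. Take the Fourier transform in $X$, and apply Step 1 and Plancherel's theorem. ∎

## 4. Estimates of the Solutions

Put $\theta_k=\min(1,k^{1/4}r)^{2/3}$ and $\Theta_k=\operatorname{diag}(1,\theta_k)$. For $r\le1$,
$$r^{2/3}\le\theta_k\le k^{1/6}r^{2/3}.\tag{4.1}$$
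Define
$$
\mathcal E_k(f)=k^{1/2}\|f\|+k^{1/4}\|\Theta_kf_r\|,\qquad
\mathcal F_k(F)=\inf\big\{\|\Theta_kF_0\|+k^{1/4}\|\Theta_kF_1\|\big\}.
$$
The infimum is over decompositions $F=F_0+\operatorname{Div}F_1$ whose terms have $(x,r)$-support compactly contained in $[0,\delta)^2$.

### 4.1. The linear estimate

**Lemma 4.** *There are $\delta,k_0,C>0$ with the following property. Let $k\ge k_0$, and let $f$ be a real $C^1$ function of $(x,r)$, compactly supported in $[0,\delta)^2$, with values in the Schwartz functions of $z$. Suppose that its spectrum in $z$ lies in $k/2\le|\zeta|\le2k$. Then*
$$
\mathcal E_k(f)\le C\big(\mathcal F_k(\mathcal P_kf)+k^{1/4}\|f\|_{\rm in}\big).\tag{4.2}
$$

*Proof.* The constants in this proof are independent of $\delta$.

*Step 1: coefficients independent of $z$.* For $a\in\mathbb R$, let $\mathcal P^a$ be (3.4) with $m,\tau,b$ replaced by $m(x,r,a),\tau_*,b_*$. We first prove (4.2) for $\mathcal P^a$, allowing the spectrum to lie in $k/4\le|\zeta|\le4k$. Take the Fourier transform in $z$. Since $f$ is real, it suffices to consider $\zeta>0$.

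By (3.2),
$$
m(x,r,a)=m(x,0,a)+\tfrac\kappa2\varrho^2,\qquad \varrho=rq^{1/2},\qquad q=\frac2\kappa\int_0^1t\,p_2(x,tr,a)\,dt .
$$
The functions $q$ and $\varrho_r=p_2/(\kappa q^{1/2})$ are bounded in $C^1$ and equal $1+O(\delta)$. Use $\varrho$ as the new normal variable. The weighted norms in $r$ and $\varrho$ are equivalent. Since $\varrho_r/\varrho-1/r=q_r/(2q)$ is bounded,
$$\operatorname{div}_j^{\,r}G=\operatorname{div}_j^{\,\varrho}(\varrho_rG)+O(1)\,G .$$
Multiplication by $\exp\big(i\zeta\int_0^xm(\bar x,0,a)\,d\bar x\big)$ removes the term $i\zeta m(x,0,a)$.

We arrive at the operator of Section 3.2, with $\varrho$ in place of $r$. Componentwise, the change of variables adds $O(|\hat f_r|+|\hat F_1|)$ to the source $F_0$. It replaces $F_1$ by a term of size $O(|\hat F_1|+\delta|\hat f_r|)$.

Apply Lemma 3, undo the scaling (3.5), and integrate in $\zeta$. We obtain (4.2) for $\mathcal P^a$, with an additional term $C(\delta+k^{-1/4})\mathcal E_k(f)$ on the right. This term is absorbed when $\delta$ is small and $k$ is large.

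*Step 2: localization in $z$.* Let $\psi$ be a real Schwartz function with $\int\psi^2=1$ and $\operatorname{supp}\hat\psi\subset[-1,1]$. Put
$$\ell=(\delta/k)^{1/2},\qquad \psi_a(z)=\ell^{-1/2}\psi\big((z-a)/\ell\big).$$
Then $\int\|\psi_ag\|^2da=\|g\|^2$ for every $g$. For large $k$, the spectrum of $\psi_af$ lies in $k/4\le|\zeta|\le4k$. Moreover,
$$
\mathcal P^a(\psi_af)-\psi_a\mathcal P_kf=\psi_a(\mathcal P^a-\mathcal P_k)f+m(x,r,a)\psi_a'f-(k^{-1/2}\tau_*\psi_a'f_2,\,0).
$$

We use (3.3), the Lipschitz bound for $m$ in $z$, and $\|f_z\|\le2k\|f\|$. They show that $\mathcal F_k$ of the right side has $L^2(da)$ norm at most
$$
C\big(\ell k+\delta k^{1/2}+\delta\ell^{-1}+k^{-1/2}\ell^{-1}\big)\|f\|+C\delta k^{1/4}\|\Theta_kf_r\|\le C\delta^{1/2}\mathcal E_k(f),
$$
provided that $k\ge\delta^{-2}$. Apply Step 1 to $\psi_af$ and take the $L^2(da)$ norm. For small $\delta$, the error is absorbed. ∎

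We fix this value of $\delta$ from now on.

### 4.2. The nonlinear terms

A *cutoff* is a smooth function $\chi(x,r,z)$ that equals $1$ near the origin, is independent of $r$ near $r=0$, and is supported in $Q_{\delta'}$ for some $\delta'<\delta$. We write $\chi\prec\chi_1$ if $\operatorname{supp}\chi\subset Q_{\delta'}$ and $\chi_1=1$ on $Q_{\delta''}$, for some $\delta'<\delta''$. Define
$$
f_k^\chi=\big(\Pi_k(\chi\tau),\ k^{1/2}\Pi_k(\chi m)\big),
$$
$$
N_\sigma(\chi)=[\chi\tau]_\sigma+[\partial_r(\chi\tau)]_{\sigma-1/4}+[\chi m]_{\sigma+1/2}+[r^{2/3}\partial_r(\chi m)]_{\sigma+1/4}.
$$
The bounds of Section 3.1 give $N_{5/4}(\chi)\le C$ for each cutoff.

**Lemma 5.** *Let $\sigma\ge5/4$, $\chi\prec\chi_1$ and $N_\sigma(\chi_1)\le N$. Then*
$$\mathcal F_k(\mathcal P_kf_k^\chi)\le Ck^{1/4-\sigma},$$
*where $C$ depends also on $\sigma$, $N$ and the cutoffs.*

*Proof.* Put $\bar\tau=\chi_1\tau$, $\bar m=\chi_1m$ and $\nu=\bar\tau^2$. To treat both equations together, set
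$$(\phi,\sigma_j,\theta)=(\tau,\sigma,1)\ \text{ if }j=1,\qquad(\phi,\sigma_j,\theta)=(m,\sigma+\tfrac12,\theta_k)\ \text{ if }j=2,$$
and let $\phi_k=\Pi_k(\chi\phi)$. We write $\simeq$ for equality modulo terms $F_0+\operatorname{div}_jF_1$ with
$$\|\theta F_0\|+k^{1/4}\|\theta F_1\|\le Ck^{1/4-\sigma_j}.$$

We use the remainder $R_k(a,g)=\Pi_k(ag)-a\Pi_kg-g\Pi_ka$, which is estimated in Lemma A. That lemma and the hypothesis bound each of
$$
[\nu]_\sigma,\quad[\nu_r]_{\sigma-1/4},\quad[\chi\phi_z]_{\sigma_j-1},\quad[\chi\tau_r]_{\sigma-1/4},\quad[r^{2/3}\chi m_r]_{\sigma+1/4},\quad[\chi_r\phi_r]_{\sigma_j-1/4}.
$$
For the last one, recall that $\chi_r$ vanishes near the wall. Now multiply (3.1) by $\chi$ and apply $\Pi_k$.

*The first-order terms.* Lemma A gives
$$
\Pi_k(\chi\phi_x)\simeq\partial_x\phi_k,\qquad \Pi_k(\bar m\,\chi\phi_z)\simeq\bar m\,\partial_z\phi_k,
$$
with errors $O(k^{-\sigma_j})$ in the norm $\|\cdot\|$. For $j=1$ it also gives $\Pi_k(\bar\tau\,\chi m_z)\simeq\bar\tau\,\partial_zm_k$.

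*The diffusion terms.* We have
$$
\Pi_k(\nu\chi g_j)=\nu\Pi_k(\chi g_j)+\chi g_j\Pi_k\nu+R_k(\nu,\chi g_j).\tag{4.3}
$$
Since $\chi g_j=\operatorname{div}_j(\chi\phi_r)-\chi_r\phi_r$, the last term equals
$$
\operatorname{div}_jR_k(\nu,\chi\phi_r)-R_k(\nu_r,\chi\phi_r)-R_k(\nu,\chi_r\phi_r).
$$
For $j=1$, all three remainders are $O(k^{-\sigma-3/4})$. For $j=2$, the same is true after multiplication by $r^{2/3}$, so by (4.1) they are $O(k^{-\sigma-7/12})$ after multiplication by $\theta_k$. In both cases $R_k(\nu,\chi g_j)\simeq0$.

The first term of (4.3) equals
$$
\operatorname{div}_j(\nu\,\partial_r\phi_k)-\nu_r\,\partial_r\phi_k-\nu\,\Pi_k\big(2\chi_r\phi_r+\phi\operatorname{div}_j\chi_r\big).
$$
By (3.2), $|\nu_r|\le Cr$. Hence this expression is $\simeq\operatorname{div}_j(\nu\,\partial_r\phi_k)$.

The middle term of (4.3) is $O(k^{-\sigma})$, which is negligible for $j=1$. For $j=2$, apply Lemma A to $\bar\tau^2$ and then to $\chi\bar\tau$. This gives
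$$\chi g_2\Pi_k\nu=2\bar\tau g_2\,\tau_k+O(k^{-\sigma-1}).$$

*Conclusion.* Multiply the second equation by $k^{1/2}$. We have proved the claim for the operator (3.4) with coefficients $\bar m$, $\bar\tau$ and $2\bar\tau g_2$. These agree with $m$, $\tau$ and $b$ on $Q_{\delta''}$.

The function $f_k^\chi$ vanishes unless $x,r\le\delta'$. On $|z|\ge\delta''$, it and its first derivatives decay in $L^2$ faster than any power of $k$, because the kernel of $\Pi_k$ decreases rapidly. Changing the coefficients therefore produces only a negligible error. ∎

### 4.3. The gain of regularity

**Lemma 6.** *Under the hypotheses of Lemma 5, suppose also that $\|f_k^\chi\|_{\rm in}\le Nk^{-\sigma}$ for all $k$. Then $N_{\sigma+1/4}(\chi)\le C$.*

*Proof.* Lemmas 4 and 5 give $\mathcal E_k(f_k^\chi)\le Ck^{1/4-\sigma}$ for $k\ge k_0$. By (4.1), this is the required bound on the frequencies $k\ge k_0$. The remaining frequencies are controlled by $N_{5/4}(\chi)$. ∎

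## 5. Proof of the Main Results

### 5.1. Proof of Lemma 1

#### 5.1.1. The perturbation

Put $s=M+2$, and use the variables (3.5) with $\zeta=k$. Fix a real nonzero $\rho\in C_c^\infty(-1,1)$. Let $\vartheta_k(r)$ be a standard smooth cutoff, supported in $[k^{-1/2},2k^{-1/8}]$ and equal to $1$ on $[2k^{-1/2},k^{-1/8}]$. Define
$$
\mu_k(r,z)=k^{-s+1/24}\,\vartheta_k(r)\,\rho(k^{3/4}z)\operatorname{Re}\big(e^{ikz}\Phi(t)\big),\qquad
h_k=u_0\,\mu_k\big(\tfrac23u_0^{3/2},z\big).
$$
The formula for $h_k$ is used near the corner point, and $h_k$ is extended by zero.

For large $k$ we have $h_k\in\mathcal X$. Each derivative costs at most a factor $Ck$, so $\|h_k\|_{C^M}\to0$. Since $r^{1/3}dr\,dz$ scales like $k^{-13/12}$ on the wave packet,
$$
\|\partial_z^n\mu_k\|_{\rm in}\le C_nk^{n-s-1/2},\qquad \|\Pi_k\mu_k-\mu_k\|_{\rm in}\le Ck^{-s-3/4}.\tag{5.1}
$$

Suppose that the lemma fails. Then, along a sequence $k\to\infty$, there are solutions with data $(u_0,w_0+h_k+e_k)$, where $e_k\in\mathcal X$ and $\|e_k\|_{C^{s+2}}\le k^{-s-2}$.

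#### 5.1.2. Uniform bounds

The variables $(r,z)$ at $x=0$ are the same for all these solutions. The trace of $\tau$ is fixed and smooth in $z$. The trace of $m$ is a fixed function that is smooth in $z$, plus $\mu_k+e_k/u_0$. The last term has $s+1$ derivatives in $z$ of size $O(k^{-s-2})$.

By (5.1), for each cutoff $\chi$ and all large $k$, the corresponding solution satisfies
$$\|f^\chi_{k'}\|_{\rm in}\le C(k')^{-s}\qquad\text{for every dyadic }k'.$$
Start from $\sigma=5/4$ and apply Lemma 6 finitely many times, with nested cutoffs. This gives a cutoff $\chi_1$ with $N_{s+1/4}(\chi_1)\le C$, uniformly in $k$.

Take $\chi\prec\chi_1$ and put $f=f_k^\chi$. Lemma 5 with $\sigma=s+1/4$, Lemma 4, and (5.1) give
$$
\mathcal F_k(\mathcal P_kf)\le Ck^{-s},\qquad
\mathcal E_k(f)\le Ck^{1/4-s},\qquad
\|f-(0,k^{1/2}\mu_k)\|_{\rm in}=o(k^{-s}).\tag{5.2}
$$

#### 5.1.3. Passage to the limit

Let $z_c(x)$ be the skin-friction line defined by $z_c'=m(x,0,z_c)$ and $z_c(0)=0$. Put
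$$
\Psi(x,z)=e^{-\lambda_0X}e^{-ik(z-z_c)}\rho\big(k^{3/4}(z-z_c)\big),\qquad
(\mathcal Ig)(t)=k^{s+5/24}\iint g\,\Psi\,dx\,dz .
$$
The $L^2(dx\,dz)$ norm of $\Psi$ is $O(k^{-5/8})$. Passing from $r$ to $t$ multiplies the weighted $L^2$ norm by $O(k^{1/6})$. Hence
$$
\|\mathcal Ig\|_{L^2(t^{1/3}dt)}\le Ck^{s-1/4}\|g\|.\tag{5.3}
$$
The same bound holds if $\Psi$ is replaced by any function dominated by
$$
\Psi^*=(1+X)e^{-X\operatorname{Re}\lambda_0}\,\mathbf 1_{\{|z-z_c|\le k^{-3/4}\}} .
$$
By (5.2) and (5.3), the functions $G^k=\Gamma\,\mathcal If$ have uniformly bounded energy. A subsequence converges weakly to a finite-energy function $G$.

Apply $\mathcal I$ to $\mathcal P_kf$, and test the result against functions of $t$ with bounded support. By the first bound in (5.2), the outcome is $O(k^{-1/4})$. We now compute it term by term.

For bounded $t$ and on the support of $\Psi$, (3.2) and (3.3) give
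$$
m-z_c'=\tfrac\kappa2r^2+O\big(k^{-3/4}(1+X)\big),\qquad |\tau-\tau_*|+|b-b_*|\le Ck^{-1/4}(1+X).
$$
Since $k\kappa r^2/2=\Gamma t^2$, it follows that
$$
-\Psi_x-\partial_z(m\Psi)=\Gamma(\lambda_0+it^2)\Psi+O(k^{1/4}\Psi^*),
$$
$$
-k^{-1/2}\partial_z(\tau\Psi)=ik^{1/2}\tau_*\Psi+O(k^{1/4}\Psi^*),\qquad
k^{1/2}b\Psi=k^{1/2}b_*\Psi+O(k^{1/4}\Psi^*).
$$
Integrate by parts in $x$ and $z$. By (5.2) and (5.3), these error terms contribute $O(k^{-1/4})$. So does the replacement of $\tau^2$ by $\tau_*^2$ in the diffusion term.

The integration in $x$ leaves a boundary term at $x=0$. By the last bound in (5.2) and the Riemann–Lebesgue lemma,
$$
k^{s+5/24}\int f\,\Psi\big|_{x=0}\,dz\longrightarrow\Big(0,\ \tfrac12\|\rho\|_{L^2}^2\,\Phi\Big)\qquad\text{in }L^2(t^{1/3}dt).
$$
Therefore
$$
(\lambda_0+it^2)G-\operatorname{Div}G'-(\alpha G_2,\ \beta G_1)=\big(0,\ \tfrac12\|\rho\|_{L^2}^2\Phi\big).
$$
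Here $\alpha=ik^{1/2}\tau_*/\Gamma$ and $\beta=k^{1/2}b_*/\Gamma$ do not depend on $k$, and $\alpha\beta=c^2$. Consequently
$$A=2\|\rho\|_{L^2}^{-2}\,\big(\beta G_1/c,\ G_2\big)$$
is a finite-energy solution of $(\lambda_0+\mathcal H)A=(0,\Phi)$. This contradicts Lemma 2(b) and proves Lemma 1. ∎

### 5.2. Proof of Theorem 1

For a rational $z_*\in Z$ and an integer $B\ge3$, let $\mathcal A(z_*,B)$ be the set of $h\in\mathcal X$ for which $(u_0,w_0+h)$ has a classical solution on $\Omega_B(z_*)$ with $\|(u,w)\|_{C^4}\le B$.

Every nonempty open subset of $\mathcal X$ contains a set $\{h:\|h-h_0\|_{C^M}<\epsilon\}$. Apply Lemma 1 to the data $(u_0,w_0+h_0)$. For large $k$, this set contains a neighborhood of $h_0+h_k$ that misses $\mathcal A(z_*,B)$. Hence $\mathcal A(z_*,B)$ is nowhere dense.

If there is a classical solution near some point of $Z$, restriction shows that $h\in\mathcal A(z_*,B)$ for a nearby rational $z_*$ and a large $B$. The union of these countably many sets is meagre. ∎

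### 5.3. Proof of Corollary 1

The Blasius flow is analytic, and $\partial_yu_B>0$. By the Cauchy–Kovalevskaya theorem in the variable $y$, the problem
$$
\tilde w_{yy}=u_B\tilde w_x+v_B\tilde w_y,\qquad \tilde w|_{y=0}=0,\qquad \tilde w_y|_{y=0}=(1-x)\,\partial_yu_B|_{y=0}
$$
has an analytic solution near $(x,y)=(0,0)$. The quotient $n=\tilde w/u_B$ satisfies
$$u_Bn_x+v_Bn_y=n_{yy}+2(\partial_yu_B/u_B)\,n_y .$$
Comparing powers of $y$ gives $n(0,y)=1-\tau_*y^3/12+O(y^4)$, where $\tau_*=\partial_yu_0(0)$.

Extend $n(0,\cdot)$ from a short interval to a smooth function $n_0$ on $[0,\infty)$, with $n_0'<0$ for $y>0$ and $n_0=e^{-y^2}$ for large $y$. For small $\epsilon>0$, put $\bar w_0=(1-\epsilon n_0)u_0$.

Near the corner, $(u_0,\bar w_0)$ is the trace of the analytic solution $(u_B,v_B,u_B-\epsilon\tilde w)$. It is therefore compatible to all orders. It also satisfies (1) with $\varepsilon/2$ in place of $\varepsilon$, it satisfies (2), and it has $Z=\mathbb T$.

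On $0\le y\le1$ we have $\partial_y\bar w_0\ge c_0$ and $\partial_y(\bar w_0/u_0)\ge c_0y^2$ for some $c_0>0$. For $h\in\mathcal X$ we have $|\partial_y(h/u_0)|\le C\|h\|_{C^4}\,y^2$. Hence (1)–(3) hold for $w_0=\bar w_0+h$ whenever $h$ lies in a small neighborhood of $0$ in $\mathcal X$. By Theorem 1 and Baire's theorem, some such $h$ also satisfies (4). ∎

## Appendix A. A Product Estimate

**Lemma A.** *Let $a,g$ be compactly supported, with $a,g,a_z,g_z$ bounded, and let $\sigma,\sigma'>0$. Then*
$$
\|R_k(a,g)\|\le Ck^{-1}\big(k^{-\sigma}[a]_\sigma+k^{-\sigma'}[g]_{\sigma'}\big),\qquad
[ag]_\sigma\le C\big([a]_\sigma+[g]_\sigma\big).
$$
*The constant depends on $\sigma,\sigma'$ and on the four supremum norms.*

*Proof.* Let $a^\flat,g^\flat$ be smooth truncations of $a,g$ to the frequencies $|\zeta|\le k/8$. The operator $\Pi_k$ annihilates $a^\flat$, $g^\flat$ and $a^\flat g^\flat$. Therefore
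$$
R_k(a,g)=[\Pi_k,a](g-g^\flat)+[\Pi_k,g^\flat](a-a^\flat)+(g^\flat-g)\Pi_ka .
$$
By Young's inequality for convolutions, both commutators have norm at most $C/k$ on $L^2(dz)$. Also $|g-g^\flat|\le C/k$. Summing dyadic pieces gives
$$\|a-a^\flat\|\le Ck^{-\sigma}[a]_\sigma,\qquad\|g-g^\flat\|\le Ck^{-\sigma'}[g]_{\sigma'}.$$
This proves the first estimate. The second follows from the first and the definition of $R_k$. ∎
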